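# Broué's abelian defect group conjecture for finite reductive groups at odd good primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G^F$ be a finite reductive group and $\ell$ an odd good prime different from the defining characteristic, with $\ell\ne3$ in type ${}^3D_4$. We prove that every $\ell$-block of $G^F$ with abelian defect groups is splendidly Rickard equivalent to its Brauer correspondent. After Jordan decomposition, the equivalence is given by the integral cohomology complex of a Deligne–Lusztig variety, as Broué predicted. The main new tool is a monotonicity property of the Wronskian of two rotating cocharacters.

## 1. Introduction

Throughout, $G$ is a connected reductive group over $\overline{\mathbb F}_p$, $F$ is a Frobenius endomorphism defining an $\mathbb F_q$-structure, $\Gamma=G^F$, and $\ell\ne p$ is a prime. Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$, with residue field $k$.

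A *splendid Rickard equivalence* between two blocks is a bounded complex $C$ of $\ell$-permutation bimodules with twisted diagonal vertices, such that $C\otimes C^\vee$ and $C^\vee\otimes C$ are homotopy equivalent to the two blocks. Its Euler characteristic is an $\ell$-permutation equivalence, and Boltje and Perepelitsky [BP] determined much of what such equivalences preserve. The central problem is their existence. Broué's conjecture [Br], in Rickard's form [Ri2], predicts one between each block with abelian defect groups and its Brauer correspondent.

**Theorem A.** *Suppose that $\ell$ is odd and good for $G$, and that $\ell\neq3$ if $(G,F)$ has a component of type ${}^3D_4$. Then every block of $\mathcal O\Gamma$ with abelian defect groups is splendidly Rickard equivalent to its Brauer correspondent.*

This covers every $\ell\ge7$ for all $G$, and every odd $\ell$ for the classical groups. By [BP, Theorem 1.6], the two blocks are also $\ell$-permutation equivalent and isotypic.

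We deduce Theorem A from the geometric form of the conjecture. A Levi subgroup is *$d$-split* if it is the centralizer of a $\Phi_d$-torus. In §2.3 we attach varieties $Y_\xi$ to such a subgroup. For $d\ge2$ they are ordinary Deligne–Lusztig varieties for particular parabolic subgroups.

**Theorem B.** *Let $\ell\mid\Phi_d(q)$, and let $b$ be a block of $\mathcal O\Gamma$ with maximal Brauer pair $(D,e)$. Suppose that $L=C_G^\circ(D)$ is a $d$-split Levi subgroup, that $D\subseteq Z(L)^\circ$, and that $C_\Gamma(D)=L^F$. Put $N=N_\Gamma(D,e)$, and let $Y_\xi$ be any of the varieties attached to $L$.*

*Then, up to homotopy equivalence, the right action of $L^F$ on $\mathrm G\Gamma_c(Y_\xi,\mathcal O)e$ extends to $N$. The resulting complex is a splendid Rickard equivalence between $\mathcal O\Gamma b$ and $\mathcal ONe$.*

**Previous results.** Broué, Malle and Michel [BMM] proved the character-theoretic form of the conjecture for unipotent blocks at large primes. The main general families for which derived equivalences were known are:

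- blocks with cyclic defect groups (Rickard, Linckelmann, Rouquier; see [Ro]);
- the split case $\ell\mid q-1$ (Puig [Pu]);
- general linear groups (Chuang–Rouquier [CR]);
- unipotent blocks of unitary groups and of types $B$ and $C$ at linear primes (Livesey [Li], Dudas–Varagnolo–Vasserot [DVV]).

Outside the split case, the geometric form was known essentially for curves and Coxeter varieties (Rouquier, Bonnafé–Rouquier, Dudas, Dudas–Rouquier; see [DR]).

Disjointness of the $\overline{\mathbb Q}_\ell$-cohomology in different degrees, conjectured in [BM, DM], is the subject of a recent preprint of Eteve [E]. It also follows from Theorem B for the blocks considered there. We claim no priority for that consequence and do not use [E]. What is new here is the vanishing of self-extensions with modular coefficients, and the resulting equivalences of blocks.

Theorem A does not cover $\ell=2$, bad primes, or the Suzuki and Ree groups. We do not identify our action of $N$ with the conjectural braid group action.

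**Method.** We write the complex of homomorphisms between two Deligne–Lusztig complexes as an integral over $F$-periodic paths of relative positions. A path may fold at a wall. Every fold that contributes increases a Wronskian, strictly so unless the fold takes place inside $L$. On a periodic path the Wronskian is therefore constant, and the few remaining paths can be computed.

The description of the relevant varieties by rotation in an eigenspace comes from [BM, DM]; see also [HN]. The use of $*$-extensions as inverse braids is familiar from Hecke categories; compare [BDuR]. The stratification is in the spirit of Deodhar's decomposition.

## 2. Deligne–Lusztig complexes

Sheaves are objects of $D^b_c(-,k)$, functors are derived, and Tate twists are ignored. We write $\mathcal F(f)$ for the pullback of $\mathcal F$ along the map given by a formula $f$. For $j:\mathbb G_m\to\mathbb A^1$ and a Kummer sheaf $\mathcal K$, possibly trivial,
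$$R\Gamma(\mathbb A^1,j_!\mathcal K)=0=R\Gamma_c(\mathbb A^1,j_*\mathcal K).\tag{1}$$

Let $\operatorname{top}X$ be the largest degree in which a complex $X$ has cohomology, with $\operatorname{top}0=-\infty$. Over a block with one simple module, a tensor product of nonzero modules is nonzero. So, over such a block, for $A$ perfect and $X$ bounded,
$$\operatorname{top}R\mathrm{Hom}(A,X)=\operatorname{top}A^\vee+\operatorname{top}X.\tag{2}$$

### 2.1. Chains

Let $L$ be an $F$-stable Levi subgroup. A *chain* is a sequence $\mathbf P=(P_0,\dots,P_r=F(P_0))$ of parabolic subgroups $P_i=LU_i$ with Levi complement $L$. Put $\nu=\dim U_i$. For a tuple $(h_0,\dots,h_{r-1})$ we always set $h_r=F(h_0)$. Define
$$\widetilde Y_{\mathbf P}=\{(h_i)\in G^r: h_{i-1}^{-1}h_i\in U_{i-1}U_i\text{ for }1\le i\le r\},\qquad Y_{\mathbf P}=\widetilde Y_{\mathbf P}/(U_0\times\dots\times U_{r-1}).$$
This is a Deligne–Lusztig variety for $G^r$ with a cyclically twisted Frobenius. The group $\Gamma$ acts on the left and $L^F$ on the right.

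Call $P_0,\dots,P_c$ *monotone* if each root changes sign at most once along it. Decomposition into root subgroups gives the following fact.

**(M)** For a monotone sequence, multiplication $\prod_{i=1}^c U_{i-1}U_i\to U_0U_c$ is a trivial bundle with fibre $U_1\times\dots\times U_{c-1}$. The same holds with $P_i$ in place of $U_i$, and the $L$-components multiply.

In particular, repetitions do not change $Y_{\mathbf P}$, and a monotone chain gives the usual Deligne–Lusztig variety of $P_0$.

Let $C_{\mathbf P}=\mathrm G\Gamma_c(Y_{\mathbf P},\mathcal O)$ be Rickard's complex of $\ell$-permutation bimodules [Ri1]. Let $R_{\mathbf P}=kC_{\mathbf P}\otimes_{kL^F}-$, with right adjoint $R^*_{\mathbf P}$. We use the same symbols for the maps on characters. We need three known facts.

**(D1)** ([Ri1], [BDR, §3.A]) The terms of $C_{\mathbf P}$ can be chosen with twisted diagonal vertices. Let $J\le L^F$ be an $\ell$-subgroup and $\iota:J\to\Gamma$ an embedding. The Brauer quotient of $C_{\mathbf P}$ at $\{(\iota(z),z)\}$ is contractible unless $\iota$ is $\Gamma$-conjugate to the inclusion. If $\iota$ is the inclusion and $J\subseteq Z(L)$, the quotient is $\mathrm{Ind}_{H^F}^{C_\Gamma(J)}kC^H_{\mathbf P\cap H}$, where $H=C_G^\circ(J)$.

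**(D2)** ([CE3, Theorem 9.12, Proposition 15.7]) Lusztig induction and restriction preserve the span of the $\ell'$-series, that is, the Lusztig series of semisimple $\ell'$-elements. Every block contains a character from an $\ell'$-series. Such characters are trivial on central $\ell$-elements.

**(D3)** ([BR, Theorem A]) The Deligne–Lusztig complexes attached to $F$-stable maximal tori and Borel subgroups containing them generate the category of perfect complexes.

### 2.2. Integrals

For sheaves $\mathcal F_1,\dots,\mathcal F_r$ on $G$, put
$$\mathcal T_G(\mathcal F_\bullet)=R\Gamma_c\Big(G^r,\ \bigotimes_i\mathcal F_i(g_{i-1}^{-1}g_i)\Big).$$
By Lang's theorem, $(g_i)\mapsto(g_{i-1}^{-1}g_i)$ is a $\Gamma$-torsor. Thus $\mathcal T_G(\mathcal F_\bullet)$ is a perfect complex of $k\Gamma$-modules. It does not change if we *merge* consecutive sheaves, replacing them by their $!$-convolution.

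**Lemma 2.1.** *Let $\mathbf P$ be a chain. Suppose that each $\mathcal F_i$ vanishes outside $P_{i-1}P_i$ and is $U_{i-1}\times U_i$-invariant. Then*
$$\mathcal T_G(\mathcal F_\bullet)\cong R_{\mathbf P}\,\mathcal T_L(\mathcal F_\bullet|_L)[-2r\nu].$$

*Proof.* On $P_{i-1}P_i\cong U_{i-1}U_i\times L$, the sheaf $\mathcal F_i$ is pulled back from $L$. By Lang's theorem in $L$, the map $((h_i),(l_i))\mapsto(h_il_i)$ makes $\widetilde Y_{\mathbf P}\times L^r$ an $L^F$-torsor over $\{(g_i):g_{i-1}^{-1}g_i\in P_{i-1}P_i\}$. The integrand pulls back to $\bigotimes\mathcal F_i(l_{i-1}^{-1}l_i)$. Now apply the Künneth formula. ∎

**Lemma 2.2.** *Let $B_0,\dots,B_r=F(B_0)$ be Borel subgroups carrying multiplicative Kummer sheaves $\mathcal L_i$, with $F^*\mathcal L_r\cong\mathcal L_0$. Suppose that*
$$\mathcal F_i(xgx')\cong\mathcal L_{i-1}(x)\otimes\mathcal F_i(g)\otimes\mathcal L_i(x')\quad\text{on }B_{i-1}\times G\times B_i.$$
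*Then $\mathcal T_G(\mathcal F_\bullet)^\vee\cong\mathcal T_G(\mathbb D\mathcal F_\bullet)[r\dim G]$, where $\mathbb D$ is Verdier duality.*

*Proof.* The left side is $R\Gamma(G^r,\mathcal G)$, where $\mathcal G=\bigotimes(\mathbb D\mathcal F_i)(g_{i-1}^{-1}g_i)$. Consider $\pi:G^r\to\prod_{i<r}G/B_i$. The factors $\mathcal L_i$ cancel under right translation. Hence, locally on the base, $\mathcal G$ is a pullback along $\pi$. The base is projective, so it suffices to show that $\pi_*\mathcal G\cong\pi_!\mathcal G[r\dim G]$.

Factor $\pi$ into a torsor under a unipotent group followed by $\mathbb G_m$-torsors. At each stage the complex is locally a pullback. The unipotent torsor contributes a shift by twice its relative dimension.

For a $\mathbb G_m$-torsor $\pi'$, let $j$ be its inclusion in the associated line bundle, and $i$ the zero section. Apply both direct images along the line bundle to the triangle $j_!\to j_*\to i_*i^*j_*$. By (1), this gives $\pi'_*\cong i^*j_*\cong\pi'_![1]$ on local pullbacks.

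The shifts add up to $r\dim G$. All the maps are canonical, hence $\Gamma$-equivariant. ∎

### 2.3. Rotating parabolic subgroups

Fix $d$ with $\ell\mid\Phi_d(q)$, and put $\alpha=2\pi/d$ and $\zeta=e^{i\alpha}$. On the cocharacter lattice $X_*(T)$ of an $F$-stable torus, $F$ acts as $q\varphi$ with $\varphi$ of finite order.

Let $T$ be an $F$-stable maximal torus, and let $\xi\in X_*(T)\otimes\mathbb C$ satisfy $\varphi\xi=\zeta\xi$. The roots vanishing on $\xi$ define an $F$-stable Levi subgroup $L$. Put
$$\xi(t)=\mathrm{Re}(e^{it}\xi),\qquad\text{so that}\quad \xi(t+\alpha)=\varphi\,\xi(t).$$
A time $t$ is *singular* if a root outside $L$ vanishes on $\xi(t)$. At other times, $\xi(t)$ defines a parabolic subgroup $P(t)=LU(t)$, and $F(P(t))=P(t+\alpha)$.

We call $\xi$ a *datum with Levi $L$* if $0$ is not singular. The groups $P(t)$, for $0\le t\le\alpha$, then form a chain. We write $Y_\xi$, $C_\xi$ and $R_\xi$ for the associated objects. Replacing $\xi$ by $e^{i\epsilon}\xi$ for small $\epsilon$ does not change them. For $d\ge2$ the chain is monotone.

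Every $d$-split Levi subgroup $L$ has a datum: take a generic $\zeta$-eigenvector in $X_*(Z(L)^\circ)\otimes\mathbb C$.

**Lemma 2.3.** *Let $\xi$ be a datum in $G$ with Levi $K$, and $\xi'$ a datum in $K$ with Levi $K'$. There is a datum $\xi''$ in $G$ with Levi $K'$ such that $kC_{\xi''}\cong R_\xi(kC_{\xi'})$ in $D^b(k\Gamma)$, up to shift.*

*Proof.* Rotate $\xi'$ slightly so that the two sets of singular times are disjoint. Take $\xi''=\xi+\epsilon\xi'$ with $\epsilon>0$ small. Near a singular time of $\xi$, the chain of $\xi''$ is monotone. Elsewhere it is $P'(t)U(t)$, where $P'(t)$ is the chain of $\xi'$.

We have $R\Gamma_c(\widetilde Y_{\xi''},k)=\mathcal T_G(k_{U''_0U''_1},k_{U''_1U''_2},\dots)$. Merge the monotone stretches using (M), and apply Lemma 2.1. ∎

Call $X\in D^b(kL^F)$ *cuspidal* if $R^*_{\xi'}X=0$ for every datum $\xi'$ in $L$ whose Levi is proper in $L$.

### 2.4. Test complexes

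Let $T\subseteq L$ be an $F$-stable maximal torus, $B_L\supseteq T$ a Borel subgroup of $L$, and $\theta:T^F\to k^\times$ a character with Kummer sheaf $\mathcal L_\theta$. We call
$$A=R_{(B_L,F(B_L))}\,\mathcal T_T(\mathcal L_\theta)$$
a *test complex* for $L$. There are finitely many of them, and they are perfect. Put
$$\tau_L(X)=\max_A\ \operatorname{top}R\mathrm{Hom}_{kL^F}(A,X).$$

Each block of $kT^F$ is local and contains one of the nonzero complexes $\mathcal T_T(\mathcal L_\theta)$. So (2), (D3) and adjunction show that $\tau_L(X)>-\infty$ for $X\ne0$. If $e$ is a block of $L^F$ with one simple module, (2) then gives an integer $c(L,e)$ such that
$$\tau_L(X)=\operatorname{top}X+c(L,e)\qquad\text{for }X\in D^b(kL^Fe).\tag{3}$$
Both $\tau$ and $c$ are invariant under conjugation by $\Gamma$.

## 3. The main estimate

**Proposition 3.1.** *Let $\xi,\eta$ be data in $G$ with Levis $L,M$ of the same dimension. If $X\in D^b(kM^F)$ is cuspidal, then*
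$$\tau_L(R^*_\xi R_\eta X)\le\tau_M(X).$$

The proof occupies this section. We may assume that $L\ne G$ and that the singular times of $\xi$ and $\eta$ are disjoint. Write $Q(t)=MV(t)$ for the parabolic subgroups of $\eta$, and put $\nu=\dim U(t)=\dim V(t)$.

Fix a test complex $A$, given by $(T,B_L,\theta)$. We must bound $\operatorname{top}R\mathrm{Hom}_\Gamma(R_\xi A,R_\eta X)$.

### Step 1. An integral over paths

We pass from $(B_0,Q_0)=(B_LU(0),Q(0))$ to $(B_r,Q_r)=(F(B_0),F(Q_0))$ in steps ordered by time. Each step changes one entry of the pair.

- *$L$-steps.* At time $0$, follow a minimal gallery of Borel subgroups containing $T$ from $B_LU(0)$ to $F(B_L)U(0)$.
- *Wall steps.* At each singular time $t\in(0,\alpha)$ of $\xi$, follow a minimal gallery from $F(B_L)U(t^-)$ to $F(B_L)U(t^+)$.
- *$Q$-steps.* At each singular time $t\in(0,\alpha)$ of $\eta$, replace $Q(t^-)$ by $Q(t^+)$.

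Write $Q_i=MV_i$. Each of the $2\nu$ roots outside $L$ becomes positive on $\xi(t)$ once in a period $2\pi$, and the multiset of these times is $\alpha$-periodic. So the number of wall steps is
$$\delta=2\nu/d.$$

Pull $\mathcal L_\theta$ back to $B_{i-1}B_i$ by the $T$-component. With $j$ the inclusion into $G$, put
$$\Delta_i=j_!\mathcal L_\theta,\qquad\nabla_i=j_*\mathcal L_\theta^{-1}.$$
Both are supported on the group $S_i=\overline{B_{i-1}B_i}$, which is a Borel subgroup or a parabolic subgroup of semisimple rank one. We have $\mathbb D\Delta_i=\nabla_i[2\dim S_i]$. For a Levi subgroup $H\supseteq T$, define $\Delta_i^H$ and $\nabla_i^H$ in the same way from the groups $B_i\cap H$.

Put $A'=\mathcal T_L(\Delta^L_\bullet)$. By (M) and Lemma 2.1, $A'$ is the tensor product of $A$ with a nonzero graded vector space.

Now merge the wall steps at each singular time. By (M), merging $c$ of them gives a sheaf whose restriction to $L$ is the convolution of the corresponding $\Delta^L_i$, shifted by $[-2(c-1)\nu]$. Lemma 2.1 therefore gives
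$$\mathcal T_G(\Delta_\bullet)\cong R_\xi A'[-2r\nu].$$

We have $\dim G-\dim L=2\nu$ and $\sum_i(\dim S_i-\dim(S_i\cap L))=r\nu+\delta$. So Lemma 2.2 gives, for one integer $s$,
$$A'^\vee\cong\mathcal T_L(\nabla^L_\bullet)[s],\qquad (R_\xi A')^\vee\cong\mathcal T_G(\nabla_\bullet)[s+2r\nu+2\delta].\tag{4}$$

Also $kC_\eta\cong R\Gamma_c(\widetilde Y_{(Q_i)},k)[2r\nu]$. Let $(g_i)$ be the coordinates in $\mathcal T_G(\nabla_\bullet)$ and $(h_i)$ those on $\widetilde Y_{(Q_i)}$. The quotient by the free diagonal action of $\Gamma$ has coordinates $y_i=g_i^{-1}h_i$ and $v_i=h_{i-1}^{-1}h_i$. Integrating out the $v_i$ gives
$$R\mathrm{Hom}_\Gamma(R_\xi A',R_\eta X)\cong(I\otimes_{kM^F}X)[s+4r\nu+2\delta],\tag{5}$$
where
$$I=R\Gamma_c\Big(G^r,\bigotimes_iK_i(y_{i-1},y_i)\Big),\qquad K_i(y,y')=R\Gamma_c\big(v\in V_{i-1}V_i,\ \nabla_i(yvy'^{-1})\big).$$
Here $K_i$ denotes the $!$-direct image to $G\times G$ with these stalks. The group $M^F$ acts by right multiplication on all the $y_i$.

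### Step 2. The Wronskian

Let $\Omega$ be the finite set of cosets $\omega=yM$ with $y^{-1}Ty\subseteq M$. Both $F$ and the Weyl group $W$ of $T$ act on $\Omega$. For each $i$, the Bruhat decomposition reads
$$G=\bigsqcup_{\omega\in\Omega}B_i\,\omega\,Q_i.$$
A subscript $\omega$ denotes conjugation by any $y\in\omega$. For example, $M_\omega=yMy^{-1}$, and $\eta_\omega={}^y\eta$ lies in $X_*(T)\otimes\mathbb C$.

Choose an inner product on $X_*(T)\otimes\mathbb R$ invariant under $W$ and $\varphi$. Define
$$w(\omega)=\big(\dot\xi(t),\eta_\omega(t)\big)-\big(\xi(t),\dot\eta_\omega(t)\big).$$
Both curves satisfy $\ddot x=-x$, so $w(\omega)$ does not depend on $t$. Since $\eta_{F\omega}(t+\alpha)=\varphi\,\eta_\omega(t)$, we have
$$w(F\omega)=w(\omega).\tag{6}$$
For a root $\beta$, the difference $w(s_\beta\omega)-w(\omega)$ is a positive multiple of
$$\langle\beta,\xi(t)\rangle\langle\beta,\dot\eta_\omega(t)\rangle-\langle\beta,\dot\xi(t)\rangle\langle\beta,\eta_\omega(t)\rangle.\tag{7}$$
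In particular, $w$ is invariant under the Weyl group $W_L$ of $L$.

**Lemma 3.2.** *Suppose that $K_i$ is nonzero at a point $(y,y')$ of $B_{i-1}\omega Q_{i-1}\times B_i\omega'Q_i$. Then $w(\omega')\ge w(\omega)$. If equality holds, then $\omega'\in W_L\omega$, and for a wall step $\omega'=\omega$.*

*Proof.* Let $t$ be the time of the step.

*$L$-steps and wall steps.* Let $\beta$ be the root of $B_i$ that is not a root of $B_{i-1}$. Since $\nabla_i$ is supported on $S_i$, we have $\omega'\in\{\omega,s_\beta\omega\}$. This settles the $L$-steps.

Consider a wall step with $\omega'=s_\beta\omega\ne\omega$. Then $\langle\beta,\xi(t)\rangle=0$ and $\langle\beta,\dot\xi(t)\rangle>0$. Also $\langle\beta,\eta_\omega(t)\rangle\ne0$, because $t$ is not singular for $\eta$. By (7), it suffices to show that $K_i(y,y')=0$ when $\langle\beta,\eta_\omega(t)\rangle>0$, that is, when $U_\beta\subseteq V_{i,\omega}$.

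By equivariance we may take $y\in\omega$. Then $K_i(y,y')$ is the compactly supported cohomology of $\nabla_i$ on $V_{i,\omega}\,yy'^{-1}$. Fibre this set by the lines $U_\beta x$. There are three cases.

- If $x\notin S_i$, the sheaf vanishes on the line.
- The case $x\in B_i$ does not occur, since it would give $y'\in B_i\omega Q_i$.
- Otherwise the line is a slice $\mathbb A^1\times\{x'\}$ of the open subset $U_\beta\dot s_\beta B_i\cong\mathbb A^1\times B_i$ of $S_i$. This open set meets $B_{i-1}B_i$ in $\mathbb G_m\times B_i$. So $\nabla_i$ restricts on the line to $j_*\mathcal K$ with $\mathcal K$ Kummer, and its compactly supported cohomology vanishes by (1).

Thus $K_i(y,y')=0$.

*$Q$-steps.* Put $B=B_{i-1}=B_i$. Nonvanishing of $K_i$ gives an element $g\in B\omega Q_{i-1}\cap B\omega'Q_i$. Choose a maximal torus and a Borel subgroup $T_M\subseteq B_M$ of $M$. Let $E_0,\dots,E_c$ be a minimal gallery of Borel subgroups containing $T_M$, from $B_MV_{i-1}$ to $B_MV_i$. Write $g\in Bx_jE_j$ with $x_j^{-1}Tx_j=T_M$. The cosets $x_jM$ lead from $\omega$ to $\omega'$.

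The root $\gamma$ gained in passing from $E_{j-1}$ to $E_j$ satisfies $\langle\gamma,\eta(t)\rangle=0<\langle\gamma,\dot\eta(t)\rangle$. Put $\beta={}^{x_{j-1}}\gamma$.

If $-\beta$ is a root of $B$, then $Bx_{j-1}E_{j-1}\subseteq Bx_{j-1}E_j$, and the coset does not change. If $\beta$ is a root of $B$, the coset either stays or is multiplied by $s_\beta$. In the latter case, (7) equals
$$\langle\beta,\xi(t)\rangle\langle\gamma,\dot\eta(t)\rangle.$$
This is nonnegative because $B\subseteq P(t)$. It is zero only if $\beta$ is a root of $L$. ∎

Stratify $G^r$ by the sequence $\omega_0,\dots,\omega_r=F\omega_0$ such that $y_i\in B_i\omega_iQ_i$. Then $I$ is an iterated extension, in $D^b(kM^F)$, of the contributions $I_{\omega_\bullet}$ of the strata.

By (6) and Lemma 3.2, the integrand vanishes on a stratum unless all the $w(\omega_i)$ are equal. So we need only consider sequences that lie in one $W_L$-orbit and satisfy $\omega_i=\omega_{i-1}$ at every wall step. Fix such a sequence.

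### Step 3. Reduction to an integral over $M$

Choose $n_i\in N_L(T)$ with $\omega_i=n_i\omega_0$ and $n_0=1$, taking $n_i=n_{i-1}$ whenever $\omega_i=\omega_{i-1}$. By Lang's theorem in $M$, there is $x\in\omega_0$ with $F(x)=n_rx$. Put $x_i=n_ix$.

Let $\Psi_i$ be the set of roots common to $B_i$ and $V_{i,\omega_i}$. Multiplication gives an isomorphism
$$(B_i\cap V^-_{i,\omega_i})\times\omega_i\times V_i\ \cong\ B_i\omega_iQ_i,$$
where $V^-_i$ is the opposite unipotent radical. The resulting retraction onto $\omega_i$ is $M$-equivariant, and its fibres are affine spaces of dimension $2\nu-|\Psi_i|$.

The integrand is invariant under the unipotent factors, so it is pulled back along these retractions. Using the coordinates $y_i=x_im_i^{-1}$ on $\omega_i$, we obtain
$$I_{\omega_\bullet}\cong\mathcal T_M(\kappa_\bullet)\Big[-2\sum_{i=1}^r(2\nu-|\Psi_i|)\Big],\qquad\kappa_i(m)=K_i(x_{i-1}m,x_i).\tag{8}$$
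The sheaves $\kappa_i$ inherit from the $\nabla_i$ the equivariance required in Lemma 2.2, for the Borel subgroups $B_i'=x_i^{-1}B_ix_i\cap M$ of $M$.

Since $n_r$ fixes $\xi$, the vector $\xi'={}^{x^{-1}}\xi$ is a datum in $M$, on the $F$-stable torus $x^{-1}Tx$. Its Levi is $x^{-1}Lx\cap M$, and its parabolic subgroups are $P'(t)=x^{-1}P(t)x\cap M$.

**Lemma 3.3.**

(a) *For an $L$-step or a $Q$-step at time $t$, the sheaf $\kappa_i$ is supported on $P'(t)$.*

(b) *Suppose that $\omega_{i-1}=\omega_i=\omega$. For a $Q$-step, suppose also that $M_\omega=L$. Then conjugation by $x_i$ identifies $\kappa_i$ with $\nabla_i^{M_\omega}[-2|\Psi_{i-1}\cup\Psi_i|]$.*

*Proof.* (a) Put $y=x_{i-1}m$ and $y'=x_i$. If $\kappa_i$ is nonzero at $m$, then $yvv'y'^{-1}\in S_i\subseteq P(t)$ for some $v\in V_{i-1}$ and $v'\in V_i$.

Choose a vector $u$ in a representation of $G$ whose line has stabilizer $P(t)$. Then $v^{-1}y^{-1}u$ and $v'y'^{-1}u$ are proportional. The vectors $y^{-1}u$ and $y'^{-1}u$ are weight vectors for $Z(M)^\circ$, and they have the same weight because $y'\in N_L(T)\,yM$.

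The elements $v^{-1}$ and $v'$ change these vectors only by terms of other weights. Hence $y^{-1}u$ and $y'^{-1}u$ are proportional. This says that $yy'^{-1}\in P(t)$, that is, $m\in P'(t)$.

(b) After conjugation, $\kappa_i(m)$ is the integral of $\nabla_i(vm)$ over $v\in V_{i-1,\omega}V_{i,\omega}$, for $m\in M_\omega$.

For an $L$-step or a wall step with root $\beta$, we have
$$S_i\cap Q_{i,\omega}=(S_i\cap V_{i,\omega})(S_i\cap M_\omega).$$
The first factor is an affine space with roots $\Psi_{i-1}\cup\Psi_i$. If $\beta$ is a root of $M_\omega$, this factor lies in the unipotent radical of $S_i$, and both $\nabla_i$ and $\nabla_i^{M_\omega}$ are pulled back from the same sheaf on the reductive quotient of $S_i$. If not, then $S_i\cap Q_{i,\omega}$ lies in $B_{i-1}$ or in $B_i$, where $\nabla_i$ is the pullback of $\mathcal L_\theta^{-1}$. In both cases $\nabla_i(vm)=\nabla^{M_\omega}_i(m)$ on $S_i\cap Q_{i,\omega}$, and the formula follows.

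For a $Q$-step we have $m\in L$, so $vm\in B_i$ forces $v\in P(t)$. The closed subvariety $V_{i-1,\omega}V_{i,\omega}$ of $G$ is $T$-equivariantly a product of root subgroups. The group $P(t)$ is the attracting set of a cocharacter of $T$. Their intersection is therefore the affine space with roots $\Psi_{i-1}\cup\Psi_i$, which lies in $U(t)$. The formula follows again. ∎

### Step 4. Strata with $M_{\omega_0}\ne L$

Here the Levi of $\xi'$ is proper in $M$. By Lemma 2.2, $\mathcal T_M(\kappa_\bullet)^\vee$ is a shift of $\mathcal T_M(\mathbb D\kappa_\bullet)$.

At a wall step, Lemma 3.3(b) shows that $\mathbb D\kappa_i$ vanishes outside $B'_{i-1}B'_i$. The wall steps at one time $t$ give a monotone sequence of groups $B_i'$. By (M), their convolution vanishes outside $P'(t^-)P'(t^+)$. At every other step, $\mathbb D\kappa_i$ is supported on $P'(t)$, by Lemma 3.3(a).

All these sheaves are invariant on both sides under the relevant unipotent radicals. By Lemma 2.1, $\mathcal T_M(\kappa_\bullet)^\vee\cong R_{\xi'}X'$ for some complex $X'$. Since $X$ is cuspidal,
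$$\mathcal T_M(\kappa_\bullet)\otimes_{kM^F}X\cong R\mathrm{Hom}(X',R^*_{\xi'}X)=0.$$
So these strata contribute nothing to (5).

### Step 5. Strata with $M_{\omega_0}=L$

Now $W_L$ fixes $\omega=\omega_0$. Hence the sequence is constant and $x\in\Gamma$. Lemma 3.3(b) applies at every step. After conjugation by $x$, (8) becomes
$$I_{\omega_\bullet}\cong\mathcal T_L(\nabla^L_\bullet)\Big[-4r\nu-2\sum_i|\Psi_{i-1}\setminus\Psi_i|\Big].$$
The sum counts how often, for $0<t<\alpha$, a root leaves the set
$$\{\beta:\ \langle\beta,\xi(t)\rangle>0\text{ and }\langle\beta,\eta_\omega(t)\rangle>0\}.$$

For a root outside $L$, these two conditions define two open half-circles in $\mathbb R/2\pi\mathbb Z$ with different endpoints. Their intersection is a single nonempty arc. So each of the $2\nu$ roots leaves once in a period $2\pi$. Since $F\omega=\omega$, the multiset of exit times is $\alpha$-periodic. The sum is therefore $2\nu/d=\delta$.

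By (4), the contribution of this stratum to (5) is exactly $R\mathrm{Hom}_{L^F}(A',{}^xX)$, with no shift. As $A'$ is $A$ tensored with a nonzero graded vector space, we conclude that
$$\operatorname{top}R\mathrm{Hom}_\Gamma(R_\xi A,R_\eta X)\le\max_{x\in\Gamma,\ {}^xM=L}\operatorname{top}R\mathrm{Hom}_{L^F}(A,{}^xX)\le\tau_M(X).$$
This proves Proposition 3.1. ∎

## 4. Vanishing of extensions

Let $e$ be a block of $L^F$ whose defect group $D$ lies in $Z(L)^\circ$. Then $D=(Z(L)^{\circ F})_\ell$. The block has one simple module, and one irreducible character $\lambda_e$ that is trivial on $D$. This character reduces to the simple module, and it vanishes on elements whose $\ell$-part is not in $D$. By (D2), it lies in an $\ell'$-series.

**Lemma 4.1.** *Every object of $D^b(kL^Fe)$ is cuspidal.*

*Proof.* Suppose not. Choose a datum $\xi'$ in $L$ with $e\,kC_{\xi'}\ne0$ whose Levi $K$ is proper and of minimal dimension. Write $R=R_{\xi'}$. By Lemma 2.3 and minimality, $R^*X$ is cuspidal for every $X\in D^b(kL^Fe)$.

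Put $\Theta=eRR^*$. Since $R^*\Theta X$ is a direct summand of $R^*R(R^*X)$, Proposition 3.1 gives
$$\tau_K(R^*\Theta X)\le\tau_K(R^*X).$$
By adjunction and (2), $\tau_K(R^*X)-\operatorname{top}X$ is a finite constant on nonzero objects of $D^b(kL^Fe)$. Hence $\operatorname{top}\Theta X\le\operatorname{top}X$.

The complex
$$\Theta(kL^Fe)=e\,kC_{\xi'}\otimes_{kK^F}kC_{\xi'}^\vee\,e$$
is nonzero and self-dual, and it has no cohomology in positive degrees. So its cohomology lies in degree $0$, and its Euler characteristic is positive.

On the other hand, $\zeta$ is an eigenvalue of $\varphi$ on the cocharacters of $Z(K)^\circ/Z(L)^\circ$. As $\ell\mid\Phi_d(q)$, there is an $\ell$-element $z\in Z(K)^F\setminus D$. Put $\psi=R^*\lambda_e$, and let $u\in K^F$ be an $\ell'$-element.

By (D2), $\psi(u)=\psi(zu)$. By (D1), $\psi(zu)$ is a linear combination of values of $\lambda_e$ at elements whose $\ell$-part is conjugate to $z$. These values are zero. So $R^*$ kills the class of the simple module of $e$, and the Euler characteristic above is zero. This is a contradiction. ∎

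Call $(\xi,L,e)$ *admissible* if $\xi$ is a datum with Levi $L$, the block $e$ of $L^F$ has defect group $D\subseteq Z(L)^\circ$, and $L=C_G^\circ(D)$.

Let $(\xi,L,e)$ and $(\eta,M,f)$ be admissible, with defect groups $D,D'$ and with $\dim L=\dim M$. Put
$$\mathcal N=\mathcal N^G(\xi,e;\eta,f)=\mathrm{Hom}^\bullet_{\mathcal O\Gamma}(C_\xi e,C_\eta f).$$
This is a complex of $\ell$-permutation $(\mathcal OL^Fe,\mathcal OM^Ff)$-bimodules. Its vertices are twisted diagonal subgroups of $D\times D'$.

Let $J\le D$, let $\psi:J\to D'$ be injective, and put $H=C^\circ_G(J)$. The Boltje–Danz formula [BP, Theorem 7.3] expresses the Brauer quotient of a tensor product over $\Gamma$ as a sum, over conjugacy classes of embeddings $J\to\Gamma$, of tensor products of Brauer quotients over the centralizers. Combined with (D1) and Frobenius reciprocity, it gives
$$\mathcal N\big(\{(z,\psi(z)):z\in J\}\big)\simeq\bigoplus_g k\,\mathcal N^H(\xi,e;{}^g\eta,{}^gf).\tag{9}$$
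Here $g$ runs over $H^F\backslash\{g\in\Gamma:g^{-1}zg=\psi(z)\text{ for all }z\in J\}$. The triples on the right are admissible in $H$.

**Lemma 4.2.** *The Euler characteristic of $\mathcal N$ is*
$$\#\{gM^F\in\Gamma/M^F:{}^g(M,f)=(L,e)\}\cdot\operatorname{rank}\mathcal OM^Ff.$$

*Proof.* We use induction on $\dim G$. If $L=G$, then $M=G$ and the claim is clear. Otherwise choose $z\in D$ not central in $G$, and put $H=C_G^\circ(z)$.

Let $\mu$ be the Lefschetz character of $\mathcal N$. The virtual $L^F$-character of $\mathcal N\otimes_{\mathcal OD'}\mathcal O$ is $\lambda_f(1)\,eR^*_\xi R_\eta\lambda_f$. By (D2), it takes the same value at $1$ and at $z$. Since $\mu(1,z')=0$ for $1\neq z'\in D'$, this says
$$\mu(1,1)=\sum_{z'\in D'}\mu(z,z').$$
Now $\mu(z,z')$ is the Euler characteristic of the Brauer quotient at $\langle(z,z')\rangle$. By (9), the right side is the sum of the Euler characteristics of $\mathcal N^H(\xi,e;{}^g\eta,{}^gf)$, over the cosets $H^Fg$ with $g^{-1}zg\in D'$.

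Every element of $\Gamma$ that conjugates $(M,f)$ to $(L,e)$ lies in exactly one of these cosets. The induction hypothesis for $H$ gives the result. ∎

**Proposition 4.3.** *As a complex of bimodules, $\mathcal N$ is homotopy equivalent to an $\ell$-permutation bimodule placed in degree $0$.*

*Proof.* By Lemma 4.1, Proposition 3.1 applies to $X=kM^Ff$. Together with (3), it gives
$$\operatorname{top}k\mathcal N\le c(M,f)-c(L,e).$$
Exchanging the two triples replaces $\mathcal N$ by its dual. So the cohomology of $k\mathcal N$ lies in the single degree $c(M,f)-c(L,e)$.

If $(L,e)$ and $(M,f)$ are $\Gamma$-conjugate, this degree is $0$. If they are not, then $k\mathcal N$ is acyclic by Lemma 4.2. The same argument applies in each group $H$ in (9). Hence every Brauer quotient of $\mathcal N$ has cohomology only in degree $0$.

A map of $\ell$-permutation modules is split injective, or split surjective, if all its Brauer quotients are injective, or surjective [Bc, §§6–7]. We can therefore remove contractible summands from both ends of $\mathcal N$ until only degree $0$ remains. ∎

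## 5. Proof of Theorem B

The triple $(\xi,L,e)$ is admissible. Since $D$ and $L$ determine each other, $N=N_\Gamma(L,e)$. The inertial quotient $E=N/L^F$ is an $\ell'$-group acting faithfully on $D$.

Put $C=C_\xi e$, and let $\Lambda=\mathrm{End}_{K^b(\mathcal O\Gamma)}(C)$, acting on the right. By Proposition 4.3 and Lemma 4.2,
$$\mathrm{End}^\bullet_{\mathcal O\Gamma}(C)\simeq\Lambda,\qquad\operatorname{rank}\Lambda=|E|\cdot\operatorname{rank}\mathcal OL^Fe.\tag{10}$$
The equivalence is one of complexes of $L^F\times L^F$-modules. So an element of $\Lambda$ fixed by a subgroup of $L^F\times L^F$ is represented by a fixed chain map, unique up to a fixed homotopy.

For $n\in N$, put
$$D_n=\{(z,n^{-1}zn):z\in D\},\qquad L_n=\{(l,n^{-1}ln):l\in L^F\}.$$

**Step 1. The bimodule $\Lambda$.** By (D1), the sum of the Brauer quotients of $C$ over all embeddings $D\to\Gamma$ is homotopy equivalent to $k\Gamma e$. An element $a\in\Lambda^{D_n}$ acts on this sum as right multiplication by an element $\mathrm{br}(a)\in kL^Fe\,n$. The maps $\mathrm{br}$ are compatible with products, and $\mathrm{br}(le)=le$ for $l\in L^F$. By (9) with $J=D$, they induce isomorphisms
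$$\Lambda(D_n)\cong kL^Fe\,n.$$

Take a $D\times D$-stable basis of $\Lambda$. Its stabilizers are twisted diagonal, so no basis element is fixed by two different groups $D_n$. Each of these $|E|$ groups fixes $\operatorname{rank}\mathcal OL^Fe$ basis elements. By (10), these elements exhaust the basis.

Since $D\times D$ is central in $L^F\times L^F$, every indecomposable summand of the bimodule $\Lambda$ therefore has some $D_n$ as vertex, and that vertex acts trivially. Grouping the summands by vertex gives
$$\Lambda=\bigoplus_{n\in N/L^F}\Lambda_n,\qquad k\Lambda_n\cong\Lambda(D_n)\cong kL^Fe\,n.\tag{11}$$
Maps between summands with different vertices lie in the radical. So a map between two bimodules of this shape is invertible as soon as it is invertible on the Brauer quotients at all the $D_n$.

**Step 2. The algebra $\Lambda$.** Let
$$\mathcal U=\{(a,n):\ n\in N,\ a\in\Lambda^{L_n},\ \mathrm{br}(a)=ne\}.$$
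Fixed vectors of $\ell$-permutation modules lift from $k$ to $\mathcal O$. So $\mathcal U\to N$ is surjective, by (11).

If $(a,1)\in\mathcal U$, then multiplication by $a$ is the identity on every $\Lambda(D_n)$, so $a$ is a unit. Thus $\mathfrak a=\ker(\mathrm{br}|_{\Lambda^{L_1}})$ lies in the radical of $\Lambda^{L_1}$. It follows that $\mathcal U$ is a group, an extension of $N$ by the pro-$\ell$ group $1+\mathfrak a$.

The pairs $(le,l)$ form a normal copy of $L^F$ in $\mathcal U$. The quotient is an extension of the $\ell'$-group $E$ by $1+\mathfrak a$, and it splits by the Schur–Zassenhaus theorem. We obtain a homomorphism $\sigma:N\to\Lambda^\times$ with
$$\sigma(l)=le\ \ (l\in L^F),\qquad\sigma(n)\in\Lambda^{L_n},\qquad\mathrm{br}(\sigma(n))=ne.$$
By Step 1, $\sigma$ induces an algebra isomorphism $\mathcal ONe\cong\Lambda$.

**Step 3. Extending the action.** The maps $c\otimes x\mapsto c\,\sigma(n)\otimes n^{-1}x$ define an action of $E$ on $C\otimes_{\mathcal OL^F}\mathcal ON$ in the homotopy category of $(\mathcal O\Gamma,\mathcal ONe)$-bimodules. Idempotents split in this category. Let $\widetilde C$ be the image of the averaging idempotent of $E$. Its terms are $\ell$-permutation bimodules with twisted diagonal vertices.

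The maps
$$c\otimes n\mapsto c\,\sigma(n),\qquad c\mapsto|E|^{-1}\sum_{n\in N/L^F}c\,\sigma(n)\otimes n^{-1}$$
identify the restriction of $\widetilde C$ to $\Gamma\times L^F$ with $C$, up to homotopy. They identify the action of $n$ with $\sigma(n)$.

By Step 2 and (10), the natural map
$$\mathcal ONe\longrightarrow\mathrm{End}^\bullet_{\mathcal O\Gamma}(\widetilde C)\cong\widetilde C^\vee\otimes_{\mathcal O\Gamma}\widetilde C\tag{12}$$
is a homotopy equivalence over $L^F\times L^F$. Averaging a contraction of its cone over the $\ell'$-group $E\times E$ shows that it is a homotopy equivalence over $N\times N$.

**Step 4. Generation.** Since $\mathcal ONe$ is a block, (12) shows that $\widetilde C$ lies in a single block of $\mathcal O\Gamma$, up to homotopy. That block is $b$, because the Brauer quotient of $bC$ at the diagonal of $D$ is $\mathrm{Br}_D(b)\,kL^Fe\ne0$.

Consider the functor $\widetilde C\otimes_{\mathcal ON}-$ on homotopy categories of bimodules with a right action of $\mathcal O\Gamma b$. It is fully faithful by (12), and $\widetilde C^\vee\otimes_{\mathcal O\Gamma}-$ is adjoint to it on both sides. In the counit triangle
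$$\widetilde C\otimes_{\mathcal ON}\widetilde C^\vee\to\mathcal O\Gamma b\to X\to,$$
the adjoint kills $X$. By the other adjunction, the connecting map is zero, so the triangle splits. The bimodule $\mathcal O\Gamma b$ is indecomposable and the first term is nonzero. Hence $X\simeq0$, and $\widetilde C$ is a splendid Rickard equivalence. ∎

The bimodule $\mathcal ON_\Gamma(D)e$ gives a splendid Morita equivalence between $\mathcal ONe$ and the Brauer correspondent of $b$ [BP, 5.2]. So Broué's conjecture holds for the blocks of Theorem B.

## 6. Proof of Theorem A

Let $d$ be the order of $q$ modulo $\ell$, and let $G^*$ be the dual group. Let $b$ be a block with abelian defect groups. It belongs to the Broué–Michel series of a semisimple $\ell'$-element $s\in G^{*F}$. Put $H=C^\circ_{G^*}(s)$.

We use induction on $\dim G$. The hypotheses on $\ell$ pass to $F$-stable Levi subgroups.

### 6.1. Jordan decomposition

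Suppose that $H\cdot C_{G^*}(s)^F$ lies in a proper $F$-stable Levi subgroup $G_1^*$. Then $b$ is splendidly Rickard equivalent to a block $b_1$ of $G_1^F$ [BDR, Theorem 7.7 and Example 7.10].

By [BP, Theorems 1.1, 1.3(d) and 1.6(a)], splendidly Rickard equivalent blocks have isomorphic defect groups and splendidly Morita equivalent Brauer correspondents. So the theorem for $b_1$ implies it for $b$. We may therefore assume:

$(*)$ *No proper $F$-stable Levi subgroup of $G^*$ contains $H\cdot C_{G^*}(s)^F$.*

We show that $b$ then satisfies the hypotheses of Theorem B.

### 6.2. Results of Cabanes and Enguehard

Under our hypotheses on $\ell$, the following facts are known. We write $T_d$ for the Sylow $\Phi_d$-subtorus of a torus $T$.

**(C1)** ([CE2, Theorems 2.5 and 4.1]) After conjugating $s$, there are a $d$-split Levi subgroup $L$ and a $d$-cuspidal character $\lambda\in\mathcal E(L^F,s)$ such that the constituents of $R_L^G\lambda$ lie in $b$. Let $e$ be the block of $\lambda$, and put $Z=Z(L)^F_\ell$. If $C_G^\circ(Z)=L$ and $C_\Gamma(Z)=L^F$, then $(Z,e)$ is a $b$-Brauer pair.

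**(C2)** ([CE2, Proposition 1.10]; see [KM, §2]) Put $H_L=C_{L^*}^\circ(s)$. Then $Z(H_L)^\circ_d=Z(L^*)^\circ_d$. Moreover, $\lambda$ corresponds under Jordan decomposition to the orbit of a $d$-cuspidal unipotent character of $H_L^F$.

**(C3)** ([CE1, Theorem 4.4]) The block of a $d$-cuspidal unipotent character of $H_L^F$ has defect group $(Z(H_L)^{\circ F})_\ell$.

**(C4)** ([CE1, Proposition 2.2]) If $G$ is simple and simply connected, and $\ell\nmid|Z(G)^F|$, then $L=C_G^\circ(Z(L)^F_\ell)$ for every $d$-split Levi subgroup $L$.

Take $L,\lambda,e$ as in (C1), and put $D=(Z(L)^{\circ F})_\ell$.

**Lemma 6.1.**

(a) *The number of rational points of $Z(H_L)^\circ/Z(L^*)^\circ$ is prime to $\ell$.*

(b) *$C_G^\circ(D)=L$.*

*Proof.* Statement (a) is invariant under isogeny. Statement (b) says that no root outside $L$ is trivial on $D$. So it suffices to prove both for the simply connected cover of $[G,G]$, with $s$ replaced by its image in the adjoint dual group. Condition $(*)$, the equality in (C2), and the existence of a $d$-cuspidal unipotent character of $H_L^F$ are all preserved.

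We can treat each $F$-orbit of simple factors separately. For an orbit of length $a$, pass to one factor and replace $(F,q,d)$ by $(F^a,q^a,d/\gcd(a,d))$. So assume that $G$ is simple and simply connected.

*The order of $s$.* By $(*)$, the element $s$ is quasi-isolated. Outside type $A$, it therefore has order at most $6$, by Bonnafé's classification [Bo].

In type $A$, write $\Gamma=\mathrm{SL}_n(\varepsilon q)$ with $\varepsilon=\pm1$, and lift $s$ to $\tilde s\in\mathrm{GL}_n(\varepsilon q)$. Conjugation by $C_{G^*}(s)^F$ multiplies $\tilde s$ by scalars, and these scalars form a group $\mu_m$ with $m\mid q-\varepsilon$. The orbits of $\mu_m$ on the eigenvalues of $\tilde s$ define an $F$-stable Levi subgroup containing $H\cdot C_{G^*}(s)^F$. By $(*)$, the eigenvalues form a single coset of $\mu_m$.

So in type $A$ the order of $s$ divides $q-\varepsilon$. Also, $x\mapsto x^{\varepsilon q}$ acts on this coset by a translation, and all its orbits have the same length.

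In every type, then, $q^4\equiv1$ modulo the order of $s$.

(a) Let $T^*$ be an $F$-stable maximal torus of $H_L$, and write $F=q\varphi$ on its cocharacters. Put $h=12$ in type ${}^3D_4$, and $h=4$ otherwise. Then $\varphi^h$ lies in the Weyl group of $G^*$. It fixes $s$, because $F(s)=s$ and $s^{q^h}=s$.

The group $C_{G^*}(s)/H$ is an $\ell'$-group, and $h$ and $d$ are prime to $\ell$. So $\varphi^{h'}$ lies in the Weyl group of $H$ for some multiple $h'$ of $d$ that is prime to $\ell$.

This element centralizes $Z(L^*)^\circ_d$, whose centralizer in $H$ is $H_L$. It therefore lies in the Weyl group of $H_L$, and acts trivially on $Z(H_L)^\circ$. Hence the number in (a) is a product of values $\Phi_j(q)$ with $j\mid h'$, and $j\ne d$ by (C2). But $\ell$ divides $\Phi_j(q)$ only when $j=d\ell^i$. This proves (a).

(b) Suppose first that $\ell\nmid|Z(G)^F|$. Since $Z(G)$ surjects onto $Z(L)/Z(L)^\circ$, we have $Z(L)^F_\ell=D$, and (C4) applies.

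Otherwise $\Gamma=\mathrm{SL}_n(\varepsilon q)$ with $\ell\mid q-\varepsilon$. Then $L$ is the determinant one subgroup of a product $\prod\mathrm{GL}_{n_i}$ with $F$-stable factors. For this value of $d$, the factors of type $A$ that can occur in $H_L$ have no $d$-cuspidal unipotent characters. So $H_L$ is a torus.

By (C2), the eigenvalues of $\tilde s$ in each $\mathrm{GL}_{n_i}$ form a single orbit under $x\mapsto x^{\varepsilon q}$. Hence all the $n_i$ are equal. It follows that $D$ contains the block-scalar matrix $(z,z^{-1},1,\dots,1)$ with $z$ of order $\ell$, and all its permutations. As $\ell$ is odd, no root outside $L$ is trivial on $D$. ∎

### 6.3. End of the proof

By the degree formula for Jordan decomposition, (C2), (C3) and Lemma 6.1(a),
$$|L^F|_\ell/\lambda(1)_\ell=|Z(H_L)^{\circ F}|_\ell=|Z(L^*)^{\circ F}|_\ell=|D|.$$
Since $\lambda$ is trivial on $D$, it is a character of defect zero of $L^F/D$. So $e$ has defect group $D$. In particular, $D=Z(L)^F_\ell$.

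Next we show that $C_\Gamma(D)=L^F$. An element $g\in C_\Gamma(D)$ normalizes $L=C_G^\circ(D)$, and hence the torus $S=Z(L)^\circ_d$. The lattice $X_*(S)$ is a $\mathbb Z[\zeta]$-module through $\varphi$, and $S^F\cong X_*(S)/(q\zeta-1)X_*(S)$.

So $g$ acts on $X_*(S)$ with finite order, and trivially modulo the prime $\mathfrak l=(\ell,q\zeta-1)$. The completion of $\mathbb Z[\zeta]$ at $\mathfrak l$ is $\mathbb Z_\ell$, and $\ell$ is odd. By Minkowski's lemma, $g$ acts trivially on $X_*(S)$. Thus $g\in C_G(S)=L$.

By (C1), $(D,e)$ is a $b$-Brauer pair. It is self-centralizing, because $e$ has defect group $D$. Since $b$ has abelian defect groups, the pair is maximal. All the hypotheses of Theorem B now hold, and Theorem A follows. ∎
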